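\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{definition*}{Definition}
\newtheorem*{remark}{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Ag}{\mathcal{A}_g}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\bG}{\mathbf{G}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\MT}{MT}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\tr}{tr}

\title{Deciding isogeny to a Jacobian}
\author{Claude}
\date{Autonomous unpublished manuscript}

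\begin{document}
\maketitle

\begin{abstract}
Can one tell, in finitely many steps, whether a given abelian variety over $\Qb$ is isogenous to a Jacobian? We show that one can, in each dimension $g$. More generally, for any subvariety $V$ of $\Ag$ there is a procedure which computes the Zariski closure of the set of points of $V$ isogenous to a given abelian variety.
\end{abstract}

\bigskip
\leftline{\bf Contents}
\medskip

1. Introduction and main results

2. Isogeny estimates

3. The height of a Mumford--Tate group

4. Rational points on homogeneous spaces

5. Isogenies into a weakly special subvariety

6. Families of weakly special subvarieties

7. Counting isogenous points

8. Decision procedures

\ \ \, References

\section{Introduction and main results}

We study the following question. An abelian variety $A$ of dimension $g$ is given by equations with algebraic coefficients. Is $A$ isogenous to the Jacobian of a curve? Isogenies are taken over $\Qb$ and need not respect polarizations. If the answer is yes, a search through all curves will reveal it. The difficulty is to know when to stop.

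Katz and Oort asked whether, for $g\ge4$, the answer is ever no. Chai and Oort \cite{CO} showed that it is, assuming the Andr\'e--Oort conjecture, and Tsimerman \cite{Ts} removed the assumption. Masser and Zannier \cite{MZ} found Hodge generic examples over fields of bounded degree. These results produce abelian varieties of particular kinds. Our first theorem treats an arbitrary given one.

\begin{thm}\label{jac}
For every $g$ there is an algorithm which, given an abelian variety of dimension $g$ over $\Qb$, decides whether it is isogenous to the Jacobian of a smooth projective curve.
\end{thm}

Nothing special about the Jacobian locus is used. Let $\Ag$ be the moduli space of principally polarized abelian varieties. Let $h$ be the logarithmic Weil height for a fixed embedding of its Satake compactification by modular forms over $\Q$.

\begin{definition*}
For $a\in\Ag(\Qb)$, the \emph{isogeny class} $\Sigma(a)$ is the set of points of $\Ag$ whose abelian variety is isogenous to that of $a$. The \emph{size} of $a$ is
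$$|a|=\max\big(2,\,[\Q(a):\Q],\,h(a)\big).$$
\end{definition*}

\begin{thm}\label{main}
Let $V\subset\Ag$ be a constructible set defined over $\Qb$. There is an algorithm which, given $a\in\Ag(\Qb)$, decides whether $V\cap\Sigma(a)$ is empty. If $V$ is closed, it also computes the Zariski closure of $V\cap\Sigma(a)$.
\end{thm}

So one can equally decide isogeny to a hyperelliptic Jacobian, or to some fibre of any fixed principally polarized abelian scheme over $\Qb$.

The shape of the closure is the subject of the Andr\'e--Pink--Zannier conjecture: it should be a finite union of weakly special subvarieties (these are recalled in \S6, and include points). Orr \cite{Or} proved this when $V$ is a curve. Richard and Yafaev \cite{RY} proved it in general, and for all Shimura varieties of abelian type. These theorems do not say which subvarieties occur, or whether any do. We deduce Theorem \ref{main} from the following effective form.

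\begin{thm}\label{bound}
Let $V\subset\Ag$ be a closed subvariety defined over $\Qb$. There is a computable function $\beta$ with the following property. If $|a|\le m$ and a maximal weakly special subvariety $W$ of $V$ meets $\Sigma(a)$, then $W$ contains a point of $\Sigma(a)$ of size at most $\beta(m)$.
\end{thm}

The algorithms, and the function $\beta$, incorporate finitely many data depending on $V$. We prove that these data exist, but give no procedure for finding them from $V$. No hypothesis is made on $a$.

Isolated points of $V\cap\Sigma(a)$ are bounded by the usual combination of isogeny estimates, point counting and the Ax--Lindemann theorem. However one then arrives at a finite list of weakly special subvarieties, it remains to decide whether a given one meets $\Sigma(a)$. This is the main problem. It asks whether the Mumford--Tate group of $a$ can be moved into a prescribed position by a \emph{rational} matrix, and the matrices which do so form a finite union of homogeneous spaces. To write these spaces down we need control of the Mumford--Tate group. The algorithms in \cite{CLV, Zy} for invariants of this group assume the Mumford--Tate conjecture. We prove an unconditional bound.

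\begin{thm}\label{mt}
There are constants $c,\kappa$, depending only on $g$, such that for every $a\in\Ag(\Qb)$ the Lie algebra of the Mumford--Tate group of $a$ is spanned, in a Siegel reduced basis of homology, by integer matrices with entries at most $c|a|^\kappa$ in absolute value.
\end{thm}

The stabilizers in our homogeneous spaces may be disconnected. Their component groups are solvable, however, because only classical groups occur in Shimura subvarieties of $\Ag$. This lets us apply the recent theorem of Demeio \cite{Dem} on the Brauer--Manin obstruction. That theorem is at present a preprint, and our results depend on it, apart from Theorem \ref{mt}. An effective Zilber--Pink theorem has also just been announced \cite{OAI}. We have not seen that work and do not use it.

In \S2 we collect the estimates of Masser and W\"ustholz, and in \S3 we deduce Theorem \ref{mt}. In \S4 we decide the existence of rational points on the relevant homogeneous spaces, and \S5 applies this to a single weakly special subvariety. In \S6 we pass to families, by cutting each family with a slice through a special point. The counting is done in \S7, and Theorems \ref{jac}--\ref{bound} are proved in \S8.

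\section{Isogeny estimates}

Let $\Lambda=\Z^{2g}$, with its standard symplectic form $\psi$. We regard the Siegel space $\HH$ as the set of $J\in\Sp_{2g}(\R)$ such that $J^2=-1$ and the form $\psi(x,Jy)$ is positive definite. Write $A_J=(\Lambda_\R,J)/\Lambda$. Let $\pi:\HH\to\Ag(\C)$ be the uniformization and $\FF\subset\HH$ Siegel's fundamental domain.

Put $\gamma\cdot J=\gamma J\gamma^{-1}$ for $\gamma\in\GL_{2g}(\R)$. Then $A_J$ and $A_{J'}$ are isogenous if and only if $J'\in\GL_{2g}(\Q)\cdot J$. Let $h_J(x+iy)=x+yJ$. The Mumford--Tate group $\MT(J)$ is the smallest $\Q$-subgroup of $\GL_{2g}$ whose real points contain $h_J(\C^\times)$. It is connected and reductive.

\begin{definition*}
We call $J$ \emph{algebraic} if $\pi(J)\in\Ag(\Qb)$, and then $|J|$ is the maximum of $|\pi(J)|$ and the absolute values of the entries of $J$. The height $H(\gamma)$ of a rational matrix is the largest height of an entry. The height $H(M)$ of a connected $\Q$-subgroup $M\subset\GL_n$ is the least integer bounding the heights of the matrices in some basis of its Lie algebra.
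\end{definition*}

The letters $c,\kappa$ denote positive constants which may change from line to line. In \S\S2--3 they depend only on $g$. We write $h_F$ for the stable Faltings height, and use the following facts.

\begin{itemize}
\item[(a)] A point $a$ is represented by a principally polarized $A$ over a number field $K$, with $[K:\Q]\le c|a|$ and $A[3]\subset A(K)$. Homomorphisms between abelian varieties with $K$-rational $3$-torsion are defined over $K$ \cite{Si}.
\item[(b)] Each of $\max(1,h)$ and $\max(1,h_F)$ is at most $c$ times the other \cite{Paz}. An isogeny of degree $n$ raises $h_F$ by at most $\frac12\log n$. By additivity of $h_F$, we have $|J\oplus J'|\le c|J||J'|$.
\item[(c)] If $J\in\FF$ is algebraic, then $|J|\le c|\pi(J)|^2$. This is Masser's matrix lemma \cite{Ma}.
\item[(d)] If $A,B$ are isogenous over a number field $K$, there is a $K$-isogeny $A\to B$ of degree at most $c\max([K:\Q],h_F(A))^\kappa$ (\cite{MW93}, \cite[Th\'eor\`eme 1.4]{GR}).
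\item[(e)] If $J$ is algebraic, $\End(A_J)\otimes\Q$ is spanned by integer matrices of height at most $c|J|^\kappa$.
\end{itemize}

To see (e), let $u\mapsto u^*$ be the adjoint for $\psi(x,Jy)$. On $\End(A_J)$ this is the Rosati involution. By \cite[Theorem and \S6]{MW94}, the discriminant of the positive integral form $\tr(uu^*)$ on $\End(A_J)$ is at most $c|J|^\kappa$. Minkowski's theorem then gives a spanning set of norm at most $c|J|^\kappa$. Finally, the entries of any real matrix $u$ satisfy
\begin{equation}\label{entries}
|u_{ij}|\le c|J|\tr(uu^*)^{1/2}.
\end{equation}

\begin{lemma}\label{small}
Let $J$ be algebraic, let $b\in\Sigma(\pi(J))$, and put $d=[\Q(b):\Q]$. Then $|b|\le c(d|J|)^\kappa$. Every $J'\in\FF$ above $b$ equals $\gamma\cdot J$ for an integer matrix $\gamma$ with $H(\gamma)\le c(d|J|)^\kappa$.
\end{lemma}

\begin{proof}
Both abelian varieties, and the homomorphisms between them, are defined over a field of degree at most $cd|J|$. So (d) and (b) bound $|b|$, and (c) bounds $|J'|$. By (e) for $J\oplus J'$, the space $\operatorname{Hom}(A_J,A_{J'})\otimes\Q$ has a basis of integer matrices of height at most $c(d|J|)^\kappa$. The determinant is a non-zero polynomial of degree $2g$ on this space. Hence some combination of the basis with coefficients in $\{0,\ldots,2g\}$ is invertible.
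\end{proof}

\begin{lemma}\label{converse}
If $J$ is algebraic, $\gamma\in\GL_{2g}(\Q)$ and $\gamma\cdot J\in\HH$, then $|\pi(\gamma\cdot J)|$ is bounded by a computable function of $|J|$ and $H(\gamma)$.
\end{lemma}

\begin{proof}
Clearing denominators gives an isogeny $A_J\to A_{\gamma\cdot J}$ of bounded degree $n$. Take $A/K$ as in (a). The target, its $3$-torsion and its polarization are defined over $K(A[3n])$. Its height is bounded by (b).
\end{proof}

\section{The height of a Mumford--Tate group}

Let $\EE=\End(\Lambda)$. Suppose that the form $\tr(uv)$ is non-degenerate on a subspace $\mathfrak n\subset\EE_\Q$. Its \emph{Casimir tensor} is $\Omega(\mathfrak n)=\sum e_i\otimes e_i'$, where $(e_i)$ and $(e_i')$ are dual bases of $\mathfrak n$.

\begin{lemma}\label{casimir}
Let $J$ be algebraic and let $\mathfrak n_\R$ be stable under $*$. Then the trace form is non-degenerate on $\mathfrak n$. If $k\ge1$ is an integer with $k\,\Omega(\mathfrak n)\in\EE\otimes\EE$, then $\mathfrak n$ is spanned by integer matrices of height at most $ck|J|^2$.
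\end{lemma}

\begin{proof}
If $(e_i)$ is an orthonormal basis of $\mathfrak n_\R$ for $\tr(uv^*)$, then $(e_i^*)$ is its dual basis. By \eqref{entries}, the coordinates of $\Omega(\mathfrak n)$ are at most $c|J|^2$. Expand $k\,\Omega(\mathfrak n)$ along the standard basis of the second factor. The coefficients are integer matrices which span $\mathfrak n$.
\end{proof}

We have $u^*=-J^{-1}uJ$ for $u\in\mathfrak{sp}_{2g}$. So the lemma applies to the Lie algebra of $\MT(J)$, and to that of any subgroup of $\Sp_{2g}$ normalized by $J$. By (c), the next result contains Theorem \ref{mt}.

\begin{thm}\label{mtJ}
If $J$ is algebraic, then the Lie algebra of $\MT(J)$ is spanned by integer matrices of height at most $c|J|^\kappa$.
\end{thm}

\begin{proof}
Put $M=\MT(J)$ and $\Omega=\Omega(\operatorname{Lie}M)$. We must bound the denominator of $\Omega$. Choose $A/K$ as in (a). Let $\Gamma\subset\GL(\widehat\Lambda)$ be the image of $\Gal(\Qb/K)$ on the full Tate module, and let $\Gamma_p$ be its $p$-adic projection.

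By Deligne \cite{De82}, the Galois group acts on the lattice of Hodge classes in $\Lambda^{\otimes r}\otimes(\Lambda^\vee)^{\otimes r}$ through a finite group. The action is trivial modulo $3$, hence trivial. Since $M$ is the fixator of all these classes, $\Gamma_p\subset M(\Q_p)$ for every $p$.

Let $C\subset\EE$ be the commutant of $\End(A)$, so that $\Omega\in C_\Q\otimes C_\Q$. Let $R\subset\widehat\EE$ be the closed $\widehat\Z$-span of $\Gamma$.

\medskip
\noindent{\bf Step 1.} \emph{There is a positive integer $b\le c|J|^\kappa$ with $b\widehat C\subset R$.}

This is a quantitative form of the proof of Tate's conjecture; compare \cite{MW95, RY}. Under left multiplication by $\Gamma$, the module $\widehat\EE$ is the Tate module of $A^{2g}$. For $m\ge1$, the submodule $R_m=R+m\widehat\EE$ is the Tate module of an abelian variety $K$-isogenous to $A^{2g}$. By (d), there is $u\in\End(A^{2g})$ such that $u\widehat\EE$ is contained in $R_m$ with index $b_m\le c|J|^\kappa$.

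As $1\in R_m$, we have $b_m1=u(y)$ for some $y\in\widehat\EE$. The map $u$ commutes with left multiplication by any $x\in\widehat C$. So $b_mx=u(xy)\in R_m$. Take for $b$ a value which $b_m$ assumes for infinitely many factorials $m$.

\medskip
\noindent{\bf Step 2.} \emph{There is a positive integer $e$, depending only on $g$, such that $e\tr((r\otimes r')\Omega)\in\Z_p$ for all $p$ and all $r,r'\in\Gamma_p$.}

First, $M$ belongs to one of finitely many conjugacy classes over $\Qb$. Indeed, $M$ is generated by the conjugates, under $M$ and under Galois, of the Hodge cocharacter. Those lying in a given maximal torus form a set stable under the Weyl group. This set projects non-trivially to each simple factor and generates $M/M^{\rm der}$, so it generates the torus. All these cocharacters have weights $0$ and $1$ on $\Lambda$. After diagonalizing, there are therefore finitely many possible tori. The roots are among the differences of the weights, and they determine the coroots through the trace form. This leaves finitely many root data and representations.

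For each class, choose a split reductive group $\mathcal M$ over $\Z$ and a homomorphism $\mathcal M\to\GL_{2g,\Z}$ which generically embeds $\mathcal M$ as a member of the class. Let $e$ be a common denominator for the Casimir tensors of these finitely many subgroups.

Identify $M$ with its model $\mathcal M$ over $\Qb_p$. The image of the compact group $\Gamma_p$ in the adjoint group can be conjugated into $\mathcal M^{\rm ad}(\overline\Z_p)$. Indeed, it fixes the barycentre of a facet of the building, and this point becomes hyperspecial over a finite extension (\cite[Lemma 2.4]{La}, \cite[Proposition 8]{Se}). The image of $\Gamma_p$ in the torus $\mathcal M/\mathcal M^{\rm der}$ is integral by compactness. The map $\mathcal M\to\mathcal M^{\rm ad}\times\mathcal M/\mathcal M^{\rm der}$ is finite, so the conjugate of $\Gamma_p$ lies in $\mathcal M(\overline\Z_p)$.

Thus there is a basis of $\Lambda\otimes\Qb_p$ in which both $\Gamma_p$ and $e\Omega$ are integral. Traces do not depend on the basis, and Step 2 follows.

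\medskip
\noindent{\bf Step 3.} By Steps 1 and 2,
$$eb^2\tr\big((x\otimes x')\Omega\big)\in\Z\qquad(x,x'\in C).$$
The algebra $C_\R$ is stable under $*$, so the trace form on $C$ has a non-zero discriminant $\delta$. It follows that $eb^2\delta^2\Omega\in C\otimes C$. By (e), $C$ is the lattice of integer solutions of a linear system with coefficients at most $c|J|^\kappa$. Hence $|\delta|\le c|J|^\kappa$, and Lemma \ref{casimir} finishes the proof.
\end{proof}

\section{Rational points on homogeneous spaces}

Let $\GG=\Gal(\Qb/\Q)$, and let $\tau\in\GG$ be complex conjugation for a fixed inclusion $\Qb\subset\C$. All homomorphisms from $\GG$ are continuous. We use freely that elimination theory, the first order theories of $\R$ and $\Q_p$, and the standard constructions with linear algebraic groups \cite{dG} are effective.

\begin{thm}[Demeio {\cite[Theorem 1.1]{Dem}}]\label{demeio}
Let $X$ be a homogeneous space, over a number field $K$, of a simply connected semisimple group, with finite solvable geometric stabilizers. Then $X(K)$ is dense in the set of points of $\prod_vX(K_v)$ orthogonal to the unramified Brauer group of $X$.
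\end{thm}

\begin{lemma}\label{embedding}
Suppose given a finite Galois extension $L/\Q$, a surjection of finite groups $\Phi\to\Gal(L/\Q)$ with solvable kernel $\Phi_0$, and $f\in\Phi$. One can decide whether $\GG\to\Gal(L/\Q)$ lifts to a homomorphism $\theta:\GG\to\Phi$ with $\theta(\tau)=f$.
\end{lemma}

\begin{proof}
Embed $\Phi$ in some $\SL_n(\Q)$ and put $X=(\SL_n\times\operatorname{Spec}L)/\Phi$, as in \cite{PS}. This is a homogeneous space of $\SL_n$ over $\Q$ with geometric stabilizer $\Phi_0$. A point $x\Phi_0$ is rational exactly when $x^{-1}\sigma(x)$ is an element of $\Phi$ above $\sigma|_L$ for every $\sigma\in\GG$. Then $\sigma\mapsto x^{-1}\sigma(x)$ is a lift, and every lift arises in this way because $H^1(\Q,\SL_n)=1$.

Let $U\subset X(\R)$ be the set of points for which $x^{-1}\tau(x)$ is $\Phi_0$-conjugate to $f$. It is open and semialgebraic. We have to decide whether it contains a rational point, and we may assume that it is not empty.

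We run two searches, as in \cite{Po}. The first looks for a rational point of $U$. The second looks for a prime $p$ with $X(\Q_p)=\emptyset$, or else for finitely many Azumaya algebras on a smooth projective compactification $\overline X$ such that no point of $U\times\prod_p\overline X(\Q_p)$ is orthogonal to all of them.

Given algebras can be tested. After spreading out, all primes outside an explicit finite set contribute zero. At each remaining place, the set of tuples of local invariants that occur is determined by first order statements.

As $X$ is geometrically unirational, $\Br\overline X$ is finite modulo $\Br\Q$. Local invariants are locally constant, and $X(\Q_p)$ is dense in $\overline X(\Q_p)$. So if the second search never ends, then Theorem \ref{demeio} shows that the first does.
\end{proof}

We now allow stabilizers of positive dimension. The reduction to the finite case follows the method of Demarche and Lucchini Arteche \cite{DLA}. We give it in full because we need it to be effective and to preserve solvability.

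\begin{prop}\label{homog}
Let $\bG=\widetilde N\times Z$, where $\widetilde N$ is a simply connected semisimple $\Q$-group and $Z$ is the unit group of a semisimple $\Q$-algebra. Let $\bG$ act on a $\Q$-variety $Y$. Let $y\in Y(\Qb\cap\R)$ have reductive stabilizer $S$ with solvable component group. From these data one can decide whether $\bG(\R)y$ contains a rational point.
\end{prop}

\begin{proof}
In this proof $S$, and the groups derived from it, are identified with their $\Qb$-points and given the discrete topology. Put
$$E=\{(x,\sigma)\in\bG(\Qb)\rtimes\GG:\ x\,\sigma(y)=y\}.$$
We can test whether $E\to\GG$ is surjective. If it is not, there is no rational point in the orbit. So suppose that it is. Then $E$ is an extension of $\GG$ by $S$, and it contains $\varepsilon=(1,\tau)$. By a section we mean a continuous homomorphic section.

\medskip
\noindent{\bf Step 1.} \emph{The orbit $\bG(\R)y$ has a rational point if and only if $E$ has a section $s$ with $s(\tau)=\varepsilon$.}

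If $by$ is rational with $b\in\bG(\R)$, we may take $b$ algebraic. Then $s(\sigma)=(b^{-1}\sigma(b),\sigma)$ is such a section.

Conversely, such a section gives a cocycle in $\bG$ which is trivial over $\R$. We have $H^1(\Q,Z)=1$, and $H^1(\Q,\widetilde N)\to H^1(\R,\widetilde N)$ is injective \cite[Theorem 6.6]{PR}. So the cocycle has the form $b^{-1}\sigma(b)$. Its value at $\tau$ is $1$, so $b$ is real, and $by$ is rational.

\medskip
\noindent{\bf Step 2.} \emph{Let $D$ be the derived group of $S^0$, and let $\varepsilon'$ be the image of $\varepsilon$ in $E'=E/D$. The condition of Step 1 holds if and only if $E'$ has a section $s'$ with $s'(\tau)=\varepsilon'$.}

Given $s'$, the preimage of $s'(\GG)$ in $E$ is an extension of $\GG$ by the connected semisimple group $D$. It contains $\varepsilon$, so it splits over $\R$. By a theorem of Borovoi \cite[Proposition 6.5]{Bo}, such an extension then has a section $s$ over $\Q$.

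This section gives $D$ a $\Q$-structure, and $\varepsilon\, s(\tau)^{-1}$ defines a class in $H^1(\R,D)$. The map $H^1(\Q,D)\to H^1(\R,D)$ is surjective \cite[Proposition 6.17]{PR}. Multiplying $s$ by a suitable cocycle, we obtain $s(\tau)=\varepsilon$. The other implication is clear.

\medskip
\noindent{\bf Step 3.} \emph{Reduction to a finite group.}

Let $T$ be the torus $S^0/D$, and put $P=E'/T$. This is a profinite group and $T$ is a discrete $P$-module. So the class of $E'$ in $H^2(P,T)$ is torsion. As $T$ is divisible, the class comes from $H^2(P,T[m])$ for some $m$. Hence there is a compact open subgroup $F\subset E'$ which maps onto $P$, with $F\cap T\subset T[m]$.

Let $n=|\GL_r(\Z/3)|$, where $r=\dim T$. By Minkowski's lemma, every $r$-dimensional torus over $\Q$ splits over a Galois extension of degree dividing $n$. So $n$ kills its $H^1$.

We claim that every section $s'$ of $E'$ is $T$-conjugate to a section of $F'=F\cdot T[mn]$. Write $s'(\sigma)=t_\sigma f_\sigma$ with $t_\sigma\in T$ and $f_\sigma\in F$. Then $\sigma\mapsto t_\sigma^m$ is a well defined cocycle for the $\Q$-structure on $T$ given by $s'$. Thus $t_\sigma^{mn}=u^{-1}\sigma(u)$ for some $u\in T$. If $v^{mn}=u$, then $vs'v^{-1}$ takes values in $F'$, as claimed.

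It therefore remains to decide whether $F'$ has a section whose value at $\tau$ is conjugate to $\varepsilon'$ under $S/D$. For a large enough finite Galois extension $L/\Q$, the elements $(1,\sigma)$ with $\sigma\in\Gal(\Qb/L)$ form an open normal subgroup of $F'$. Let $\Phi$ be the quotient. Sections of $F'$ correspond to lifts $\GG\to\Phi$ of $\GG\to\Gal(L/\Q)$. The kernel of $\Phi\to\Gal(L/\Q)$ is an extension of $S/S^0$ by $T[mn]$, so it is solvable.

Finally, $F$ is specified by a number field and finitely many elements $(x,\sigma)$ defined over it, and the properties required of $F$ can be checked. So a suitable $F$ can be found by search. There are finitely many elements of $F'$ above $\tau$, and we can test which are conjugate to $\varepsilon'$. Apply Lemma \ref{embedding} to each of those.
\end{proof}

\section{Isogenies into a weakly special subvariety}

A semisimple group is \emph{classical} if its simple factors over $\Qb$ are of types $A$, $B$, $C$ or $D$. We allow the trivial group. A superscript $+$ denotes the identity component of a real Lie group.

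\begin{lemma}\label{solvable}
Let $\widetilde N$ be a simply connected classical group over $\Qb$, and let $M$ be a connected reductive group acting on it by automorphisms. Then the fixed subgroup is reductive and has solvable component group.
\end{lemma}

\begin{proof}
As $M$ is connected, it acts through the adjoint group, and we may assume that $\widetilde N$ is simple. There is a central isogeny from $\widetilde N$ to a group $N_1$ equal to $\SL_n$, $\Sp_n$ or $\mathrm{SO}_n$. Again because $M$ is connected, the fixed subgroup is the full preimage of the centralizer in $N_1$ of a connected reductive subgroup.

Decompose the standard representation of $N_1$ into isotypic parts for that subgroup. For $\SL_n$, the centralizer is the kernel of a character on a product of general linear groups. In the other cases it has index at most two in a product of general linear, symplectic and orthogonal groups. In every case it is reductive with abelian component group. Passing to a central extension preserves solvability of the component group.
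\end{proof}

\begin{thm}\label{orbit}
There is a computable function $\beta_0$, depending only on $g$, with the following property. Let $J_1,J_2\in\HH$ be algebraic. Let $N\subset\Sp_{2g}$ be a connected classical $\Q$-group normalized by $\MT(J_2)$, and let $Z$ be the centralizer of $\MT(J_1)$ in $\GL_{2g}$. Suppose that $|J_1|,|J_2|,H(N)\le m$, and that $\gamma\in\GL_{2g}(\Q)$ satisfies
$$\gamma\cdot J_1\in N(\R)^+\cdot J_2.$$
Then $N(\R)^+\gamma Z(\R)$ contains a rational matrix $\gamma_0$ with $H(\gamma_0)\le\beta_0(m)$.
\end{thm}

Since $Z(\R)$ commutes with $J_1$, we then also have $\gamma_0\cdot J_1\in N(\R)^+\cdot J_2$.

\begin{proof}
Consider any pair $(M,N)$ of the following kind. The group $M\subset\GL_{2g}\times\GL_{2g}$ is connected reductive over $\Q$, with projections $\rho_1,\rho_2$. The group $N\subset\Sp_{2g}$ is connected classical over $\Q$ and is normalized by $\rho_2(M)$. Let $Z$ be the centralizer of $\rho_1(M)$, which is the unit group of a semisimple algebra. Put
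$$Y=\{y\in\GL_{2g}:\ y\rho_1(x)y^{-1}\in N\rho_2(x)\text{ for all }x\in M\}.$$
This is a $\Q$-variety. If $\widetilde N$ is the simply connected cover of $N$, then $\bG=\widetilde N\times Z$ acts on $Y$ by $y\mapsto nyz^{-1}$.

The orbits are open. Indeed, let $y\in Y$ and put $\varphi=y\rho_1y^{-1}$. Then $\varphi(M)$ normalizes $N$. If $\xi y$ is tangent to $Y$ at $y$, then $\xi-\operatorname{Ad}\varphi(x)\xi\in\operatorname{Lie}N$ for all $x\in M$. By complete reducibility, $\xi$ is the sum of an element of $\operatorname{Lie}N$ and an element commuting with $\varphi(M)$. So $\xi y$ is tangent to the orbit.

Hence $Y$ is smooth, and each $\bG(\R)$-orbit in $Y(\R)$ is a union of connected components. The stabilizer of $y$ is isomorphic to the subgroup of $\widetilde N$ fixed by $\varphi(M)$, so Lemma \ref{solvable} applies to it.

Choose a real algebraic point in each component of $Y(\R)$. By Proposition \ref{homog}, we can decide which of their $\bG(\R)$-orbits contain a rational point. In each one that does, we find such a point by search. This computes a number $\beta(M,N)$ such that every $\bG(\R)$-orbit with a rational point has one of height at most $\beta(M,N)$.

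Now take $M=\MT(J_1\oplus J_2)$, so that $\rho_i(M)=\MT(J_i)$. By Theorem \ref{mtJ} in dimension $2g$, we have $H(M)\le cm^\kappa$. There are finitely many pairs as above with $H(M)\le cm^\kappa$ and $H(N)\le m$, and they can be listed. Let $\beta_0(m)$ be the largest of their numbers $\beta(M,N)$.

It remains to see that $\gamma\in Y$. By hypothesis, $\gamma h_{J_1}\gamma^{-1}=nh_{J_2}n^{-1}$ for some $n\in N(\R)^+$. The $x\in M$ with $\gamma\rho_1(x)\gamma^{-1}\in N\rho_2(x)$ therefore form a $\Q$-subgroup containing the image of $(h_{J_1},h_{J_2})$. So they form all of $M$. As $\widetilde N(\R)$ is connected, the orbit $\bG(\R)\gamma$ is $N(\R)^+\gamma Z(\R)$.
\end{proof}

\section{Families of weakly special subvarieties}

\begin{definition*}
A \emph{family} consists of a Shimura subdatum of the Siegel datum, with group $G$, a connected component $X\subset\HH$ of its domain, and a decomposition $G^{\rm der}=N\cdot N'$ as an almost direct product of connected normal $\Q$-subgroups. Then $X=X_1\times X_2$, where $N(\R)^+$ acts transitively on $X_1$ and trivially on $X_2$, and $N'(\R)^+$ does the opposite. The \emph{members} of the family are the sets $\pi(X_1\times\{x_2\})$. A subvariety of $\Ag$ is \emph{weakly special} if it is a member of some family.
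\end{definition*}

We recall some standard facts \cite{De79}. The group $G^{\rm der}$ is classical, $\MT(J)\subset G$ for all $J\in X$, and $X$ contains special points, which are algebraic. For suitable congruence quotients $\Sh_i$ of $X_i$, the map $\pi$ induces a finite morphism
$$\iota:\Sh_1\times\Sh_2\to\Ag$$
defined over $\Qb$. The members of the family are the varieties $W_z=\iota(\Sh_1\times\{z\})$.

\begin{thm}\label{geometry}
Let $V\subset\Ag$ be a closed subvariety.
\begin{enumerate}
\item \emph{(Ax--Lindemann \cite{PT}.)} Let $\alpha$ be a semialgebraic analytic map from a connected semialgebraic manifold to $\HH$. If the image of $\pi\circ\alpha$ lies in $V$, then it lies in a weakly special subvariety of $V$.
\item \emph{(\cite{Ul}, \cite[Proposition 6.3]{DR}.)} There are finitely many families such that every maximal weakly special subvariety of $V$ is a member of one of them.
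\end{enumerate}
\end{thm}

Fix a closed $V$ defined over $\Qb$, fix such a finite list, and consider one family in it. Let $\Theta\subset\Sh_2$ be the set of $z$ for which $W_z$ is a maximal weakly special subvariety of $V$. This means that $W_z\subset V$, and that no member of a listed family lies in $V$ and strictly contains $W_z$. So $\Theta$ is constructible over $\Qb$.

Fix a special point $J^{\rm sp}=(x_1^{\rm sp},x_2^{\rm sp})\in X$, and let $o\in\Sh_1(\Qb)$ be the image of $x_1^{\rm sp}$.

\begin{definition*}
For $J=(x_1,x_2)\in X$ put $J^\flat=(x_1^{\rm sp},x_2)$. The \emph{slice} of the family is the constructible set $\Xi=\iota(\{o\}\times\Theta)$.
\end{definition*}

\begin{lemma}\label{noarc}
The set $\pi^{-1}(\Xi)$ contains no non-constant semialgebraic arc.
\end{lemma}

\begin{proof}
Suppose that it contains one, $\alpha$. We may take $\alpha$ injective and analytic on $(0,1)$. Let $\widetilde\Theta\subset X_2$ be the preimage of $\Theta$. The set $\pi^{-1}(\Xi)$ is the union of the countably many $\Sp_{2g}(\Z)$-translates of $\{x_1^{\rm sp}\}\times\widetilde\Theta$. After translating $\alpha$, uncountably many of its points lie in $\{x_1^{\rm sp}\}\times\widetilde\Theta$.

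By analyticity, all of $\alpha$ lies in the closed analytic set of $J\in\{x_1^{\rm sp}\}\times X_2$ with $\pi(N(\R)^+\cdot J)\subset V$. Apply Theorem \ref{geometry}(1) to the map $(n,t)\mapsto n\cdot\alpha(t)$. We obtain a weakly special subvariety of $V$, of dimension greater than $\dim X_1$, which contains $W_z$ for some $z\in\Theta$. This contradicts the maximality of $W_z$.
\end{proof}

The map $J\mapsto J^\flat$ need not preserve isogeny, and this is the obstacle to induction described in \cite[\S1]{Or}. The next lemma shows that it does preserve isogeny within the double cosets of Theorem \ref{orbit}. Grouping isogenous points by conjugacy classes of homomorphisms is an idea of Richard and Yafaev \cite{RY}.

\begin{lemma}\label{slice}
Let $J\in\HH$, and let $Z$ be the centralizer of $\MT(J)$. Let $\gamma_0,\gamma_1\in\GL_{2g}(\Q)$ be such that $J_i=\gamma_i\cdot J$ lies in $X$ for $i=0,1$, and suppose that $\gamma_1\in G^{\rm der}(\R)^+\gamma_0Z(\R)$. Then $A_{J_0^\flat}$ and $A_{J_1^\flat}$ are isogenous.
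\end{lemma}

\begin{proof}
Put $M=\MT(J)$, and let $\varphi_i:M\to G$ be conjugation by $\gamma_i$. By hypothesis, $\varphi_1$ is the conjugate of $\varphi_0$ by some $nn'$, with $n\in N(\R)^+$ and $n'\in N'(\R)^+$. In particular
$$J_1^\flat=n'\cdot J_0^\flat.$$

Let $q_1:G\to N^{\rm ad}$ and $q_2:G\to G/N$ be the natural maps. The map $(q_1,q_2)$ is surjective with finite central kernel. As $J^{\rm sp}$ is special, $q_1h_{J^{\rm sp}}$ factors through a $\Q$-torus $T\subset N^{\rm ad}$. Let $P_i$ be the identity component of
$$\{(x,t,w)\in G\times T\times M:\ q_1(x)=t,\ q_2(x)=q_2\varphi_i(w)\}.$$
It is a $\Q$-group, and $P_i\to T\times M$ is an isogeny.

Conjugation of the first coordinate by $n'$ defines an isomorphism $j:P_{0,\R}\to P_{1,\R}$ over $T\times M$. Since $P_0$ is connected, there is at most one homomorphism $P_{0,\C}\to P_{1,\C}$ over $T\times M$. So $j$ is invariant under $\operatorname{Aut}(\C)$, and is defined over $\Q$.

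Let $p_i:P_i\to\GL_{2g}$ be the first projection. The representations $p_0$ and $p_1j$ of $P_0$ are defined over $\Q$, and are isomorphic over $\R$ through $n'$. They are therefore isomorphic over $\Q$. That is, some $u\in\GL_{2g}(\Q)$ satisfies $uxu^{-1}=n'xn'^{-1}$ for all $x\in p_0(P_0)$.

Finally, $J_0^\flat$ lies in both $N'(\R)^+\cdot J^{\rm sp}$ and $N(\R)^+\cdot J_0$. So $q_1h_{J_0^\flat}=q_1h_{J^{\rm sp}}$ and $q_2h_{J_0^\flat}=q_2\varphi_0h_J$. Thus $(h_{J_0^\flat},q_1h_{J^{\rm sp}},h_J)$ maps $\C^\times$ into $P_0(\R)$, and $J_0^\flat\in p_0(P_0)(\R)$. It follows that $u\cdot J_0^\flat=n'\cdot J_0^\flat=J_1^\flat$.
\end{proof}

\section{Counting isogenous points}

The argument here is that of Habegger--Pila \cite{HP} and Orr \cite{Or}. As in \cite{MZ}, we keep track of the dependence on the isogeny class.

\begin{prop}\label{count}
Let $\Xi\subset\Ag$ be constructible over $\Qb$, and suppose that $\pi^{-1}(\Xi)$ contains no non-constant semialgebraic arc. There are constants $c,\kappa$, depending only on $\Xi$, such that
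$$|b|\le c|a|^\kappa\qquad\text{for all }a\in\Ag(\Qb),\ b\in\Xi\cap\Sigma(a).$$
\end{prop}

\begin{proof}
For $J\in\HH$ put
$$Y_J=\{\gamma\in\GL_{2g}(\R):\ \gamma\cdot J\in\FF\cap\pi^{-1}(\Xi)\}.$$
By Peterzil--Starchenko \cite{PeS}, these sets form a definable family in $\R_{\rm an,exp}$. We apply Pila's form of the Pila--Wilkie theorem \cite[Theorem 3.6]{Pi}. For each $\epsilon>0$, the rational points of $Y_J$ of height at most $B$ lie in at most $c_\epsilon B^\epsilon$ blocks contained in $Y_J$, where $c_\epsilon$ is independent of $J$.

A block is connected and locally semialgebraic. So the map $\gamma\mapsto\gamma\cdot J$ is constant on each block, since otherwise its image would contain a non-constant semialgebraic arc. Hence the rational points of $Y_J$ of height at most $B$ give at most $c_\epsilon B^\epsilon$ points of $\Xi$.

Take $J\in\FF$ above $a$. Let $k$ be a number field of definition for $\Xi$, and put $d=[\Q(b):\Q]$. The point $b$ has at least $d/([k:\Q]\,|a|)$ conjugates over $k(a)$. All have degree $d$ and lie in $\Xi\cap\Sigma(a)$. By Lemma \ref{small} and (c), each comes from a rational point of $Y_J$ of height at most $c(d|a|)^\kappa$. With $\epsilon=1/(2\kappa)$ we get
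$$d/|a|\le c(d|a|)^{1/2}.$$
So $d\le c|a|^3$, and Lemma \ref{small} bounds $|b|$.
\end{proof}

\section{Decision procedures}

Fix a closed subvariety $V$ over $\Qb$. We take as given the finitely many families of \S6, equations for their maps $\iota$ and points $o$, and integers bounding the constants met so far. \emph{Bounded} will mean bounded by a computable function of an integer $m\ge|a|$. The points of $\Ag(\Qb)$ of bounded size lie in a finite set which can be listed.

\begin{proof}[Proof of Theorem \ref{bound}]
Choose $J\in\FF$ above $a$. By (c), $|J|$ is bounded. The subvariety $W$ is a member $W_z$ of one of our families, with $z\in\Theta$. Since $W$ meets $\Sigma(a)$, there is $\gamma\in\GL_{2g}(\Q)$ such that $\gamma\cdot J\in X$ and the $X_2$-coordinate of $\gamma\cdot J$ lies above $z$.

\medskip
\noindent{\bf Step 1: A small point in the family.}
We have $X=G^{\rm der}(\R)^+\cdot J^{\rm sp}$. Apply Theorem \ref{orbit} to $J$, $J^{\rm sp}$ and the group $G^{\rm der}$. It gives a rational matrix $\gamma_0\in G^{\rm der}(\R)^+\gamma Z(\R)$ of bounded height, with $\gamma_0\cdot J\in X$.

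By Lemma \ref{converse}, $\pi(\gamma_0\cdot J)$ has bounded size. As $\iota$ is finite, the image $(w_0,z_0)$ of $\gamma_0\cdot J$ in $\Sh_1\times\Sh_2$ lies in a computable finite set. So
$$a'=\iota(o,z_0)=\pi\big((\gamma_0\cdot J)^\flat\big)$$
has bounded size.

\medskip
\noindent{\bf Step 2: A small point of $W$.}
The point $b'=\iota(o,z)=\pi((\gamma\cdot J)^\flat)$ lies in $W\cap\Xi$. By Lemma \ref{slice}, it lies in $\Sigma(a')$. By Lemma \ref{noarc} and Proposition \ref{count}, it has bounded size.

\medskip
\noindent{\bf Step 3: A small point of $W\cap\Sigma(a)$.}
Choose $\delta\in\Sp_{2g}(\Z)$ such that $J_2=\delta\cdot(\gamma\cdot J)^\flat$ lies in $\FF$. By Step 2 and (c), $|J_2|$ is bounded. The group $N_2=\delta N\delta^{-1}$ is classical and is normalized by $\MT(J_2)$. The Casimir tensor of its Lie algebra has the same denominator as that of $\operatorname{Lie}N$. So $H(N_2)$ is bounded, by Lemma \ref{casimir}. Moreover
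$$W=\pi\big(N_2(\R)^+\cdot J_2\big),\qquad \delta\gamma\cdot J\in N_2(\R)^+\cdot J_2.$$
Theorem \ref{orbit} now gives a rational matrix $\gamma_1$ of bounded height with $\gamma_1\cdot J\in N_2(\R)^+\cdot J_2$. The point $\pi(\gamma_1\cdot J)$ lies in $W\cap\Sigma(a)$, and has bounded size by Lemma \ref{converse}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
First let $V$ be closed. Given $a$, choose an integer $m\ge|a|$, and list a finite subset of $V(\Qb)$ containing all its points of size at most $\beta(m)$. Keep the points $b$ which are isogenous to $a$. This can be decided, since homomorphisms between two given abelian varieties over $\Qb$ are computable (\cite{Lo}; see also \cite[\S7]{AL}).

For each such $b$ and each family, compute the finitely many points $(w,z)\in\iota^{-1}(b)$. Keep the varieties $W_z$ which lie in $V$, and let $V_a$ be the union of all those kept.

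Every point of $V\cap\Sigma(a)$ lies in a maximal weakly special subvariety of $V$. By Theorem \ref{bound}, that subvariety is one of those kept. So $V\cap\Sigma(a)\subset V_a$. Conversely, each $W_z$ that was kept has the form $\pi(N(\R)^+\cdot J')$ with $\pi(J')\in\Sigma(a)$. The rational points of $N(\R)^+$ are dense in it, so $\Sigma(a)$ is dense in $W_z$. Thus $V_a$ is the Zariski closure of $V\cap\Sigma(a)$.

A constructible set is a finite union of sets $V\setminus V'$, with $V$ and $V'$ closed. Such a set meets $\Sigma(a)$ if and only if $V_a\not\subset V'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{jac}]
Divide the given abelian variety by a maximal isotropic subgroup of the kernel of a polarization. This gives a point $a\in\Ag(\Qb)$ in the same isogeny class. The Jacobians of smooth curves of genus $g$ form a constructible subset of $\Ag$ defined over $\Q$. Apply Theorem \ref{main} to it.
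\end{proof}

\begin{remark}
The bounds in Theorem \ref{mtJ} and Proposition \ref{count} are polynomial. The function $\beta$ is only shown to be computable, because Lemma \ref{embedding} finds its solutions by search. The dependence on $V$ enters through Theorem \ref{geometry}(2) and the counting constant. The effective methods of \cite{Bi, BD} bear on both, but we have not tried to make the algorithm uniform in $V$.
\end{remark}

\end{document}
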